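\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\sL{\mathcal L}
\def\sE{\mathcal E}
\def\sH{\mathcal H}
\def\eps{\varepsilon}
\def\pf{\noindent{\bf Proof.} }

\begin{document}

\title[Quotients of fractional $p$-harmonic functions]{Boundary continuity of quotients of fractional $p$-harmonic functions on non-smooth open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quotient of two nonnegative solutions of a fractional $p$-Laplace equation that vanish outside an open set $D$ within a ball. For $p\ge2$, we show that the quotient is H\"older continuous up to the boundary when $D$ satisfies a corkscrew condition. This covers all Lipschitz and non-tangentially accessible domains, and the kernel may be merely measurable. For the fractional $p$-Laplacian with any $1<p<\infty$, we show that the quotient has a logarithmic modulus of continuity in an arbitrary open set, with constants independent of the set. Consequently, an open set carries at most one nonnegative solution vanishing on its complement, up to a constant factor.
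\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$ and let $D\subset\R^d$ be open. Consider two positive solutions $u,v$ of an elliptic equation in $D$ that vanish on a common portion of the boundary. The boundary Harnack principle (BHP) says that $u/v$ is bounded there. A finer question is whether $u/v$ has boundary limits, and at what rate they are attained. This finer property is the one used to identify Martin kernels and to prove regularity of free boundaries.

For the Laplacian in Lipschitz domains, BHP is due to Ancona \cite{A}, Dahlberg \cite{Da} and Wu \cite{Wu}. Jerison and Kenig \cite{JK} proved that $u/v$ is H\"older continuous in non-tangentially accessible (NTA) domains. For linear equations one passes from boundedness to continuity by applying BHP repeatedly to $u-\lambda v$. For nonlinear equations $u-\lambda v$ is not a solution, and continuity is a separate problem. For the $p$-Laplacian in Lipschitz domains, Lewis and Nystr\"om obtained boundedness in \cite{LN1} and H\"older continuity in \cite{LN2}. The latter rests on the nondegeneracy of the gradient near the boundary. Boundedness has recently been extended to uniform domains by Hara \cite{Ha}.

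For linear non-local operators, less geometry is needed. Bogdan \cite{Bo} proved BHP and H\"older continuity of quotients for the fractional Laplacian in Lipschitz domains. Bogdan, Kulczycki and Kwa\'snicki \cite{BKK} proved BHP and the existence of boundary limits in arbitrary open sets. See \cite{JuK,RS,CC} for other linear operators. Chen and Wang \cite{CW} characterized the scale invariant BHP for a large class of jump processes by a comparison between the Green function and the mean exit time. They showed that the latter is then the boundary decay rate of harmonic functions.

Much less is known for the fractional $p$-Laplacian with $p\ne2$. In $C^{1,1}$ domains, the quotient of a solution by ${\rm dist}(\cdot,D^c)^s$ is H\"older continuous \cite{IMS,IM}. A global boundary Harnack inequality is given in \cite{At}, fundamental solutions in cone-like domains are studied in \cite{BQ}, and a strong comparison principle is proved in \cite{LW}. The closest earlier work is that of Nystr\"om \cite{Ny}, who develops the Lewis--Nystr\"om comparison theory for the fractional $p$-Laplacian in Reifenberg flat domains. Flatness admits Lipschitz domains only when the Lipschitz constant is small. To our knowledge, it has remained open whether quotients are H\"older continuous in general Lipschitz domains, and whether they have boundary limits in general open sets.

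In this paper we answer the first question affirmatively for $p\ge2$, and the second for all $1<p<\infty$.

\smallskip

We now describe the setting. Fix $s\in(0,1)$, $p\in(1,\infty)$ and $\Lambda\ge1$. Let $K$ be a symmetric measurable kernel with
\begin{equation}\label{e:K}
\Lambda^{-1}\le K(x,y)|x-y|^{d+sp}\le\Lambda .
\end{equation}
Put $J(t):=|t|^{p-2}t$ and $[u]:=u(x)-u(y)$. We consider
$$
\sL u(x):={\rm p.v.}\int_{\R^d}J([u])K(x,y)\,dy,\qquad
\sE(u,\varphi):=\frac12\iint J([u])[\varphi]K\,dx\,dy .
$$
The choice $K(x,y)=|x-y|^{-d-sp}$ gives the fractional $p$-Laplacian. For an open set $U$, let $W^{s,p}_0(U)$ be the closure of $C_c^\infty(U)$ in $W^{s,p}(\R^d)$.

\begin{defn}\label{D:1}
Let $B$ be a ball meeting $D$. We write $u\in\sH(D,B)$ if the following hold.
\begin{enumerate}
\item[(i)] $u\ge0$ on $\R^d$ and $\int u(y)^{p-1}(1+|y|)^{-d-sp}dy<\infty$.
\item[(ii)] $u\eta\in W_0^{s,p}(D\cap B)$ for every $\eta\in C_c^\infty(B)$.
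\item[(iii)] There is a constant $f_u\ge0$ such that $\sE(u,\varphi)=f_u\int\varphi$ for all $\varphi\in C_c^\infty(D\cap B)$.
\end{enumerate}
We call $u$ non-trivial if it does not vanish a.e.\ on $\R^d$.
\end{defn}

Condition (ii) says that $u$ vanishes on $B\setminus D$. The case $f_u=0$ is that of $\sL$-harmonic functions. Allowing $f_u>0$ brings in the torsion function $w\in W_0^{s,p}(D\cap B)$, which solves $\sL w=1$ and is the mean exit time when $p=2$. Non-trivial members of $\sH(D,B)$ are continuous and positive in $D\cap B$; see \eqref{e:Ho} and \eqref{e:Har}.

Our first result makes no assumption on $D$.

\begin{thm}\label{T1}
Let $1<p<\infty$ and $K(x,y)=|x-y|^{-d-sp}$. There are $C,\alpha>0$ depending only on $(d,s,p)$ with the following property. For every open set $D$, $z_0\in\R^d$, $r>0$ and all non-trivial $u,v\in\sH(D,B(z_0,2r))$,
$$
\Big|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\Big|\le C\Big(\log\Big(e+\frac r{|x-y|}\Big)\Big)^{-\alpha}
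\quad\hbox{for }x\ne y\in D\cap B(z_0,r).
$$
In particular, $u/v$ has a positive finite limit at each point of $\partial D\cap B(z_0,r)$.
\end{thm}

\begin{defn}
Let $\kappa\in(0,1)$ and $R_0\in(0,\infty]$. We call $D$ a corkscrew open set with characteristics $(R_0,\kappa)$ if, for all $z\in\partial D$ and $r<R_0$, the set $D\cap B(z,r)$ contains a ball of radius $\kappa r$, and $|B(z,r)\setminus D|\ge\kappa|B(z,r)|$.
\end{defn}

Lipschitz domains with any Lipschitz constant are corkscrew open sets, and so are NTA domains. No connectedness is required. The following is our main result.

\begin{thm}\label{T2}
Let $p\ge2$, let $K$ satisfy \eqref{e:K}, and let $D$ be a corkscrew open set with characteristics $(R_0,\kappa)$. There are $C,\alpha>0$ depending only on $(d,s,p,\Lambda,\kappa)$ such that for $z_0\in\R^d$, $r<R_0$ and all non-trivial $u,v\in\sH(D,B(z_0,2r))$,
$$
\Big|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\Big|\le C\Big(\frac{|x-y|}r\Big)^{\alpha}
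\quad\hbox{for }x,y\in D\cap B(z_0,r).
$$
\end{thm}

Letting $r\to\infty$ in these theorems gives uniqueness of the Martin kernel with pole at infinity.

\begin{cor}
Assume the hypotheses of Theorem \ref{T1}, or those of Theorem \ref{T2} with $R_0=\infty$. If $u,v$ are non-trivial and belong to $\sH(D,B(0,r))$ for all large $r$, then $u$ is a constant multiple of $v$.
\end{cor}

\begin{remark}
\begin{enumerate}
\item[(i)] Taking $v=w$ shows that every solution is, near the boundary, a positive continuous multiple of the torsion function. Under the hypotheses of Theorem \ref{T2} the multiple is H\"older continuous.
\item[(ii)] For $1<p<2$ we obtain only the logarithmic modulus. We do not know whether Theorem \ref{T2} holds in that range.
\end{enumerate}
\end{remark}

Our starting point is the key idea of \cite{CW}, which also appears in \cite{BKK,CC}. By the L\'evy system formula, jumps leaving a ball act inside it as a source term. The boundary behavior is that of the mean exit time once this source dominates all other contributions. In \cite{CW} the domination is proved by the box method of Bass and Burdzy \cite{BB}, which slices the domain into level sets.

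We apply this idea to the \emph{difference} of two solutions. Lemma \ref{L:source} replaces the L\'evy system formula, and Lemma \ref{L:energy} shows that the source controls $(u-\lambda v)_+$. A De Giorgi iteration then gives a pointwise comparison, which suffices for Theorem \ref{T1}.

That comparison loses a power of the oscillation at each scale, because the linearized kernel $|[v]|^{p-2}K$ may degenerate. It therefore cannot give a H\"older rate. For Theorem \ref{T2} we slice according to the level sets of $u/v$, and propagate from scale to scale a polynomial bound of high degree on their size. This step loses no power and needs no nondegeneracy of the gradient. The pointwise comparison is used again only at the end. Two further devices are borrowed: we treat the far field as a single averaged value as in \cite{BKK,JuK}, and we sum tails over scales as in \cite{Si}.

Section 2 contains the comparison estimates and the proof of Theorem \ref{T1}. Theorem \ref{T2} is proved in Section 3. The Appendix gives the proof of a local bound.

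\section{Continuity of quotients on arbitrary open sets}

In this section $D$ is any open set, $1<p<\infty$, and $K$ satisfies \eqref{e:K}. Unless stated otherwise, the constants $c,C$ depend only on $(d,s,p,\Lambda)$. Write $B_r:=B(0,r)$, $\bar p:=p\wedge2$ and $\gamma:=\bar p-1$. Define
$$
T_r(u;z):=f_u+\int_{|y-z|>r}\frac{u(y)^{p-1}}{|y-z|^{d+sp}}\,dy,\qquad T_r(u):=T_r(u;0).
$$
Our hypotheses are preserved by translations, dilations and multiplication by $\lambda>0$. The function $\tilde u=\lambda u(z+r\,\cdot)$ satisfies $T_1(\tilde u)=\lambda^{p-1}r^{sp}T_r(u;z)$.

We use two known estimates, proved in \cite{DKP} for $f_u=0$ and in \cite[Sections 6 and 8]{Co} with a bounded right-hand side. If $u\ge0$ on $\R^d$ and $\sL u\le f_u$ weakly in $B(x,4\rho)$, then
\begin{equation}\label{e:LB}
\sup_{B(x,\rho)}u\le C\Big(\rho^{-d}\int_{B(x,2\rho)}u^p\Big)^{1/p}+C\big(\rho^{sp}T_\rho(u;x)\big)^{1/(p-1)} .
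\end{equation}
If moreover $\sL u=f_u$ there, then for some $\alpha_0>0$ and all $\rho'\le\rho$,
\begin{equation}\label{e:Ho}
\mathop{\rm osc}_{B(x,\rho')}u\le C(\rho'/\rho)^{\alpha_0}\Big(\sup_{B(x,2\rho)}u+\big(\rho^{sp}T_\rho(u;x)\big)^{1/(p-1)}\Big).
\end{equation}

Let $u\in\sH(D,B)$, and let $\varphi\in W^{s,p}(\R^d)$ have compact support in $B$ with $0\le\varphi\le Cu$. By the lattice property of $W^{s,p}_0$, we have $\varphi\in W_0^{s,p}(D\cap B)$. So $\varphi$ is a valid test function for every member of $\sH(D,B)$.

The next lemma is deduced from \eqref{e:LB} in the Appendix.

\begin{lem}\label{L:sup}
There is $C_0\ge4$ such that every $u\in\sH(D,B(z,C_0r))$ satisfies
$$
\sup_{B(z,2r)}u^{p-1}\le Cr^{sp}T_r(u;z),\qquad\hbox{and hence}\qquad T_{r/2}(u;z)\le CT_r(u;z).
$$
\end{lem}

Let $\sE_1$ be defined as $\sE$, with the integral restricted to $B_1\times B_1$.

\begin{defn}
Let $u,v\in W^{s,p}(B_1)$ take values in $[0,M]$, and put $h:=(u-v)_+$. We say that $(u,v)$ \emph{has source} $k>0$ if
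\begin{equation}\label{e:H}
\sE_1(u,\varphi)\le M\int\varphi\qquad\hbox{and}\qquad\sE_1(u,\varphi)-\sE_1(v,\varphi)\le-k\int\varphi
\end{equation}
for all $\varphi\in W^{s,p}(B_1)$ that vanish outside $B_{1/2}$ and satisfy $0\le\varphi\le Ch$ for some $C$.
\end{defn}

\begin{lem}\label{L:source}
Let $u,v\in\sH(D,B_{C_0})$ with $T_1(u),T_1(v)\le M_1$. For $x\in B_{1/2}$ put $t:=v(x)$ and
$$
S(x):=f_v-f_u+\int_{|y|>1}\big(J(v(y)-t)-J(u(y)-t)\big)K(x,y)\,dy .
$$
If $S\ge k>0$ a.e.\ on $B_{1/2}\cap\{u>v\}$, then $(u,v)$ has source $k$, with $M$ depending only on $(d,s,p,\Lambda,M_1)$.
\end{lem}

\pf Both functions are bounded on $B_1$ by Lemma \ref{L:sup}. The equation for $u$ reads
\begin{equation}\label{e:reg}
\sE_1(u,\varphi)=\int\varphi(x)\Big(f_u+\int_{|y|>1}J(u(y)-u(x))K(x,y)\,dy\Big)dx .
\end{equation}
The bracket is at most $CT_1(u)$, which gives the first inequality in \eqref{e:H}. Where $\varphi(x)>0$ we have $J(u(y)-u(x))\le J(u(y)-v(x))$. Subtracting \eqref{e:reg} for $v$ gives the second inequality. \qed

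\smallskip

In the next two lemmas the constants may also depend on $M$. Fix $\chi=\chi(d,s,p)>1$ such that $W^{s,p}(B_1)$ embeds in $L^{p\chi}(B_1)$.

\begin{lem}\label{L:energy}
Suppose $(u,v)$ has source $k$. Let $1/4\le a<b\le1/2$, $a':=(a+b)/2$ and
$$
\tau:=\sup_{x\in B_{a'}}\int_{B_1\setminus B_b}\frac{h(y)^\gamma}{|x-y|^{d+sp}}\,dy .
$$
There is $c_0>0$ such that, if $\tau\le c_0k$, then
\begin{equation}\label{e:energy}
k\int_{B_a}h+\Big(\int_{B_a}h^{3p\chi}\Big)^{1/\chi}\le C(b-a)^{-p}\int_{B_b}h^{\bar p}.
\end{equation}
\end{lem}

\pf Take $\eta\in C_c^\infty(B_{a'})$ with $0\le\eta\le1$, $\eta=1$ on $B_a$ and $|\nabla\eta|\le C/(b-a)$. For a pair $(x,y)$ put
$$
\bar\eta:=\eta(x)\vee\eta(y),\qquad H:=h(x)\vee h(y),\qquad\sigma:=|[u]|+|[h]| .
$$
With double integrals taken over $B_b\times B_b$, define
$$
I_1:=\iint\bar\eta^p\sigma^{p-2}[h]^2K,\qquad I_2:=\iint\bar\eta^p\sigma^pH^2K,\qquad Z:=(b-a)^{-p}\int_{B_b}h^{\bar p}.
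$$
These are finite, and $\iint H^q|[\eta]|^pK\le C_qZ$ for every $q\ge\bar p$.

\emph{Step 1.} We test the first inequality of \eqref{e:H} with $ug$, where $g:=h^2\eta^p$. Both $g(x)$ and $g(y)$ differ from $\bar\eta^pH^2$ by at most
$$
\Theta:=2\bar\eta^pH|[h]|+p\bar\eta^{p-1}H^2|[\eta]| .
$$
Hence $J([u])[ug]\ge\bar\eta^pH^2|[u]|^p-C\sigma^{p-1}\Theta$. By Young's inequality, for any $\epsilon>0$,
$$
\sigma^{p-1}\Theta\le\epsilon\bar\eta^p\sigma^pH^2+C_\epsilon\bar\eta^p\sigma^{p-2}[h]^2+C_\epsilon H^2|[\eta]|^p .
$$
Distinguishing whether $|[h]|\le|[u]|$ or not, we also have
$$
\sigma^pH^2\le C|[u]|^pH^2+C\sigma^{p-2}[h]^2 .
$$
The pairs with one point outside $B_b$ contribute at most $C(b-a)^{-sp}\int_{B_b}h^2\le CZ$ in absolute value, and $M\int ug\le CZ$. Taking $\epsilon$ small, we get
\begin{equation}\label{e:I2}
I_2\le CI_1+CZ .
\end{equation}

\emph{Step 2.} We test the second inequality of \eqref{e:H} with $\varphi:=h\eta^p$. Let $G:=J([u])-J([u]-[h])$. We claim that
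$$
\big(J([u])-J([v])\big)[\varphi]\ge G[\varphi].
$$
There is equality if $h(x)$ and $h(y)$ are both positive or both zero. If $h(x)>0=h(y)$, then $[\varphi]\ge0$ and $[u]-[h]=v(x)-u(y)\ge[v]$. The remaining case is symmetric, so the claim holds.

The quantity $G$ has the sign of $[h]$, and $|G|\asymp\sigma^{p-2}|[h]|$. Therefore
$$
G[\varphi]\ge c\bar\eta^p\sigma^{p-2}[h]^2-C\Theta',\qquad\Theta':=\bar\eta^{p-1}\sigma^{p-2}|[h]|\,H|[\eta]| .
$$
If $p\ge2$, two applications of Young's inequality give
$$
\Theta'\le\epsilon\bar\eta^p\big(\sigma^{p-2}[h]^2+\sigma^pH^2\big)+C_\epsilon H^2|[\eta]|^p .
$$
If $p<2$, then $(\sigma^{p-2}|[h]|)^{p/(p-1)}\le\sigma^{p-2}[h]^2$, and so
$$
\Theta'\le\epsilon\bar\eta^p\sigma^{p-2}[h]^2+C_\epsilon H^p|[\eta]|^p .
$$
For $x\in B_{a'}$ and $y\in B_1\setminus B_b$ we have $G[\varphi]\ge-Ch(y)^\gamma\varphi(x)$. Altogether,
$$
cI_1+k\int\varphi\le C\epsilon(I_1+I_2)+C_\epsilon Z+C\tau\int\varphi .
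$$
Choosing $\epsilon$ and $c_0$ small and using \eqref{e:I2}, we obtain $I_1+I_2+k\int\varphi\le CZ$.

\emph{Step 3.} Since $H\le M$ and $2p\ge2$,
$$
|[h^3\eta]|^p\le C\bar\eta^p\sigma^pH^2+CH^2|[\eta]|^p .
$$
Thus $\|h^3\eta\|^p_{W^{s,p}(B_b)}\le CZ$, and the Sobolev inequality completes the proof. \qed

\begin{lem}\label{L:point}
There are $c_1>0$ and $P\ge1$ with the following property. If $(u,v)$ has source $k\in(0,1]$ and $\int_{B_1}h\le c_1k^P$, then $u\le v$ a.e.\ in $B_{1/4}$.
\end{lem}

\pf Put $a_j:=\frac14+2^{-j-2}$, $Y_j:=\int_{B_{a_j}}h^{\bar p}$ and $Y:=\int_{B_1}h^{\bar p}\le Cc_1k^P$. Define $\vartheta\in(0,1)$ by $\bar p=\vartheta+3p\chi(1-\vartheta)$, and let $\nu:=(1-\vartheta)(\chi-1)>0$. Fix $L$ with $L^{\gamma/\bar p}\ge2^{1+d+sp}$ and $L^\nu\ge2^{p\chi}$. We prove by induction that $Y_j\le YL^{-j}$, which implies the lemma.

This is clear for $j=0$. Suppose it holds up to $j$, and take $a=a_{j+1}$, $b=a_j$ in Lemma \ref{L:energy}. Splitting $B_1\setminus B_b$ into annuli and using H\"older's inequality, we find
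$$
\tau\le CY^{\gamma/\bar p}+C\sum_{i<j}2^{i(d+sp)}Y_i^{\gamma/\bar p}\le CY^{\gamma/\bar p}.
$$
This is at most $c_0k$ if $P$ is large and $c_1$ is small. By \eqref{e:energy} and H\"older's inequality,
$$
Y_{j+1}\le\Big(\int_{B_a}h\Big)^\vartheta\Big(\int_{B_a}h^{3p\chi}\Big)^{1-\vartheta}\le Ck^{-1}2^{jp\chi}Y_j^{1+\nu}\le Ck^{-1}Y^\nu\cdot YL^{-j}.
$$
Finally, $Ck^{-1}Y^\nu\le1/L$ if $P$ is large and $c_1$ is small. \qed

\smallskip

As a preliminary step, we use this lemma to bound the quotient.

\begin{lem}\label{L:bdd}
If $u,v\in\sH(D,B(z,C_0r))$ are non-trivial, then
$$
u^{p-1}\le C\,\frac{T_r(u;z)}{T_r(v;z)}\,v^{p-1}\quad\hbox{a.e.\ in }B(z,r/4).
$$
\end{lem}

\pf Both tails are positive by Lemma \ref{L:sup}. By scaling, it suffices to find $\epsilon>0$ such that $T_1(v)=1$ and $T_1(u)\le\epsilon$ imply $u\le v$ in $B_{1/4}$.

Lemma \ref{L:sup} gives $u^{p-1}\le C\epsilon$ on $B_1$. So $t=v(x)$ satisfies $t^{p-1}\le C\epsilon$ wherever $u(x)>v(x)$. We have
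$$
J(v(y)-t)\ge2^{1-p}v(y)^{p-1}-Ct^{p-1},\qquad J(u(y)-t)\le u(y)^{p-1}.
$$
Hence $S\ge c-C\epsilon$ at such points. Since $\int_{B_1}h\le C\epsilon^{1/(p-1)}$, Lemmas \ref{L:source} and \ref{L:point} apply when $\epsilon$ is small. \qed

\smallskip

We record two consequences. First, let $v\in\sH(D,B)$ be non-trivial and $B(x,C_0\rho)\subset D\cap B$. Comparing $v$ with the constant $1$ gives the interior Harnack inequality
\begin{equation}\label{e:Har}
v^{p-1}\asymp\rho^{sp}T_\rho(v;x)>0\quad\hbox{on }B(x,\rho/4).
\end{equation}

Second, in Theorems \ref{T1} and \ref{T2} we may assume that $r=1$, and that both $u$ and $v$ are normalized by
$$
f_u+\int u(y)^{p-1}(1+|y-z_0|)^{-d-sp}dy=1 .
$$
Put $r_0:=1/(8C_0)$ and let $z\in B(z_0,3/2)$. Lemma \ref{L:sup} gives $T_\rho(u;z)\asymp T_\rho(v;z)\asymp1$ for $\rho\in[r_0,4r_0]$. By Lemma \ref{L:bdd}, there is $Q=Q(d,s,p,\Lambda)\ge1$ such that
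\begin{equation}\label{e:Q}
Q^{-1}v\le u\le Qv\ \hbox{ in }B(z,r_0),\qquad T_\rho(u;z)\asymp T_\rho(v;z)\ \hbox{ for }\rho\le r_0 .
\end{equation}

\begin{lem}\label{L:osc}
Let $K(x,y)=|x-y|^{-d-sp}$. There are $A,C_*\ge1$ and $c_*>0$ such that the following holds for $\epsilon\in(0,1)$ and $R:=C_*\epsilon^{-A}$. Let $u,v\in\sH(D,B_{C_0R})$ be non-trivial, with
$$
u\le v\ \hbox{ in }B_R,\qquad T_R(u)\le T_R(v),\qquad T_1(u)\le(1-\epsilon)T_1(v).
$$
Then $u^{p-1}\le(1-c_*\epsilon^A)v^{p-1}$ in $B_{1/4}$, and $T_{1/4}(u)\le(1-c_*\epsilon^A)T_{1/4}(v)$.
\end{lem}

\pf Normalize $T_1(v)=1$, so that $v\le M$ on $B_1$ for a constant $M\ge1$. The second conclusion follows from
$$
T_{1/4}(v)-T_{1/4}(u)\ge T_1(v)-T_1(u)\ge\epsilon\ge c\epsilon T_{1/4}(v).
$$
For the first, let $\delta\in(0,1/2)$ and consider the function $S$ of the pair $(u,(1-\delta)v)$. Here $t\in[0,M]$. Replacing $(1-\delta)v(y)$ by $v(y)$, and $f_{(1-\delta)v}$ by $f_v$, changes $S$ by at most $C\delta^\gamma$. After this replacement, split $S$ into the integral $S_1$ over $1<|y|\le R$ and the rest $S_2$. Put
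$$
X_1:=\int_{1<|y|\le R}\frac{v^{p-1}-u^{p-1}}{|y|^{d+sp}}\,dy,\qquad X_2:=T_R(v)-T_R(u).
$$
Then $X_1,X_2\in[0,1]$ and $X_1+X_2\ge\epsilon$.

For $\xi\ge0$, distinguishing whether $\xi\ge2MR^s$ or not, we have
$$
|J(\xi-t)-\xi^{p-1}|\le CR^{-s}\xi^{p-1}+CR^{s(p-1)} .
$$
Also $\big|K(x,y)|y|^{d+sp}-1\big|\le C/R$ for $|y|>R$ and $x\in B_{1/2}$. Hence $S_2\ge X_2-CR^{-s}$.

The integrand of $S_1$ is nonnegative. If $p\ge2$, it is at least $c(v-u)^{p-1}|y|^{-d-sp}$, while $v^{p-1}-u^{p-1}\le C(v-u)v^{p-2}$. H\"older's inequality gives $X_1\le CS_1^{1/(p-1)}$. If $p<2$, it is at least $c(v-u)(v+M)^{p-2}|y|^{-d-sp}$, while $v^{p-1}-u^{p-1}\le(v-u)^{p-1}$. H\"older's inequality gives $X_1\le CS_1^{p-1}$.

With $q:=(p-1)\vee(p-1)^{-1}$, we conclude that
$$
S\ge c\epsilon^q-CR^{-s}-C\delta^\gamma .
$$
Moreover $(u-(1-\delta)v)_+\le M\delta$ on $B_1$. Take $\delta=c'\epsilon^A$, with $A$ and $C_*$ large and $c'$ small. Then Lemmas \ref{L:source} and \ref{L:point} apply with $k=c\epsilon^q/2$, and give $u\le(1-\delta)v$ in $B_{1/4}$. \qed

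\medskip

\noindent{\bf Proof of Theorem \ref{T1}.}
Normalize as in \eqref{e:Q}, and translate so that $x=0$. For $\rho\le r_0$, let $[a(\rho),b(\rho)]$ be the smallest closed interval that contains $T_\rho(u)/T_\rho(v)$ and all values of $(u/v)^{p-1}$ on $D\cap B_\rho$. For $\rho'<\rho$, the number $T_{\rho'}(u)/T_{\rho'}(v)$ is a weighted average of points of this interval. So the intervals shrink as $\rho$ decreases. Put $\omega(\rho):=\log(b(\rho)/a(\rho))$. By \eqref{e:Q}, $\omega(r_0)\le C$.

Let $\theta\in(0,1)$, $\epsilon:=\theta/4$ and $R:=C_*\epsilon^{-A}$, and suppose $\omega(\rho)\ge\theta$. Then $T_{\rho/R}(u)/T_{\rho/R}(v)$ is either at most $e^{-\theta/2}b(\rho)$ or at least $e^{\theta/2}a(\rho)$. After a dilation, Lemma \ref{L:osc} applies in the first case to the pair $(u,b(\rho)^{1/(p-1)}v)$, and in the second to $(a(\rho)^{1/(p-1)}v,u)$. In both cases
$$
\omega\big(\rho/(4R)\big)\le\omega(\rho)-c\theta^A .
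$$
Starting from $r_0$, this can happen at most $C\theta^{-A}$ times. Thus $\omega(\rho)<\theta$ whenever $\log(1/\rho)\ge C\theta^{-A-1}$. Together with \eqref{e:Q}, this proves the theorem with $\alpha=1/(A+1)$. \qed

\section{H\"older continuity in corkscrew open sets}

Throughout this section we assume the hypotheses of Theorem \ref{T2}, with $r=1$ and the normalization leading to \eqref{e:Q}. Constants may now also depend on $\kappa$. We fix a point of $\partial D\cap B(z_0,3/2)$ and take it as the origin. For $r\le r_0$ put
$$
N_r:=\big(r^{sp}T_r(v)\big)^{1/(p-1)} .
$$
By Lemma \ref{L:sup}, $v\le CN_r$ on $B_{2r}$, and $N_{r/2}\asymp N_r$.

\begin{lem}\label{L:geo}
Let $r\le r_0$.
\begin{enumerate}
\item[\rm(i)] There is a ball $E_r\subset D\cap(B_r\setminus B_{\kappa r/2})$ of radius $cr$ on which $v\ge cN_r$. There is a constant $\varrho\in(0,1)$ with $T_r(v)\le\varrho\,T_{\kappa r/2}(v)$.
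\item[\rm(ii)] For each $\epsilon>0$ there is $R$, independent of $r$ and $v$, such that $v\le\epsilon N_r$ on $B_{r/R}$.
\end{enumerate}
\end{lem}

\pf (i) Let $B(x,\kappa r)\subset D\cap B_r$. Then $|x|\ge\kappa r$, because $0\notin D$. With $\rho:=\kappa r/C_0$ we have $T_\rho(v;x)\ge cT_{2r}(v)\ge cT_r(v)$. By \eqref{e:Har}, we may take $E_r:=B(x,\rho/4)$. Integrating over $E_r$ gives $T_{\kappa r/2}(v)\ge(1+c)T_r(v)$.

(ii) Scale so that $r=1$ and $N_1=1$. Put $\theta:=(\kappa/2)^{1/d}$, $\rho_j:=(\theta/4)^j$ and $M_j:=M_0(1-\delta)^j$, with $M_0$ large and $\delta$ small. It suffices to show by induction that $v\le M_j$ on $B_{\rho_j}$. The case $j=0$ is Lemma \ref{L:sup}.

Assume the bound up to $j$, and let $\tilde v:=v(\theta\rho_j\,\cdot)/M_j$. Then $\tilde v\le1$ on $B_{1/\theta}$, and $\tilde v$ vanishes on a subset of $B_{1/\theta}\setminus B_1$ of measure at least $c$. At points of $B_{1/2}$ where $\tilde v>1-\delta$, the bracket in \eqref{e:reg} for $\tilde v$ is therefore at most
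$$
-c+C\sum_{l\ge0}(\theta/4)^{spl}\big((1-\delta)^{-l}-1+\delta\big)^{p-1}+CM_0^{1-p}\big((\theta/4)^{sp}(1-\delta)^{1-p}\big)^j .
$$
The series accounts for the annuli covered by the induction hypothesis. The last term accounts for $f_v$ and the exterior of the original unit ball. For $\delta$ small and $M_0$ large, the total is at most $-c/2$.

So the pair $(\tilde v,1-\delta)$ has source $c/2$ with $M=1$, and $h\le\delta$. For small $\delta$, Lemma \ref{L:point} gives $\tilde v\le1-\delta$ on $B_{1/4}$. This is the bound for $j+1$. \qed

\smallskip

By Lemma \ref{L:geo}, we can fix a constant $R\ge2/\kappa$ such that
\begin{equation}\label{e:sep}
2Q^2\sup_{B_{r/R}}v\le\inf_{E_r}v\quad\hbox{for all }r\le r_0 .
\end{equation}
Let $r_j:=r_0(4R)^{-j}$, and let $\mu_j\in[Q^{-1},Q]$ be a median of $u/v$ on $E_{r_j}$. For $\lambda\in\R$ define
\begin{gather*}
A_j^\pm(\lambda):=\frac1{N_{r_j}|B_{r_j}|}\int_{B_{r_j}}\big(\pm(u-\lambda v)\big)_+,\\
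\Sigma_j^\pm(\lambda):=\varrho^j+\sum_{i=0}^j\varrho^{j-i}A_i^\pm(\lambda).
\end{gather*}
Thus $A_j^\pm(\lambda)$ measures the part of $B_{r_j}$ where $u/v$ is above or below $\lambda$, and $\Sigma_j^\pm$ adds the influence of larger scales. Let $P$ be the exponent from Lemma \ref{L:point}.

\begin{lem}\label{L:level}
There is $C_1\ge1$ such that the following hold for both signs and all $j\ge0$.
\begin{enumerate}
\item[\rm(i)] The function $t\mapsto A_j^\pm(\pm t)$ is non-increasing and $C_1$-Lipschitz, and it vanishes for $t\ge Q$. Moreover $A_{j+1}^\pm\le C_1A_j^\pm$.
\item[\rm(ii)] $\pm(\mu_j-\lambda)\le C_1A_j^\pm(\lambda)$ for all $\lambda$.
\item[\rm(iii)] If $g:=\pm(\lambda-\mu_j)\ge C_1\Sigma_j^\pm(\lambda)$, then
\begin{equation}\label{e:star}
A_{j+1}^\pm(\lambda)\le\frac{C_1}g\int_0^\infty A_j^\pm(\lambda\pm t)\,dt .
\end{equation}
If in addition $A_j^\pm(\lambda)\le g^P/C_1$, then $A_{j+1}^\pm(\lambda)=0$.
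\end{enumerate}
\end{lem}

\pf Part (i) follows from \eqref{e:Q}, the bound $v\le CN_{r_j}$ on $B_{r_j}$, and $N_{r_{j+1}}\asymp N_{r_j}$. Part (ii) follows by integrating over the half of $E_{r_j}$ on which $\pm(u/v-\mu_j)\ge0$.

For (iii), consider the sign $+$. We may assume $\lambda<Q$, since otherwise $A^+_{j+1}(\lambda)=0$. Then $\lambda\in[Q^{-1},Q]$. Rescale so that $r_j/R=1$ and $T_1(v)=1$. Then $r_{j+1}=1/4$, and $N_{r_j}$, $N_{r_{j+1}}$ and $T_{r_j}(v)$ are all comparable to $1$. Also $T_1(u)\le C$ by \eqref{e:Q}. We estimate the function $S$ of the pair $(u,\lambda v)$, in which $t=\lambda v(x)$.

By \eqref{e:sep}, both $u$ and $\lambda v$ are at least $2t$ on $E_{r_j}$. On half of this ball we have $\lambda v-u\ge gv\ge cg$. So the positive part of the integrand in $S$ contributes at least $cg$.

For the negative part, let $i\le j$ and $y\in B_{r_i}\setminus(B_{r_{i+1}}\cup B_1)$. Since $p\ge2$,
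$$
J(u(y)-t)-J(\lambda v(y)-t)\le CN_{r_i}^{p-2}(u-\lambda v)_+(y),\qquad K(x,y)\le Cr_i^{-d-sp}.
$$
This region therefore contributes no less than $-CT_{r_i}(v)A_i^+(\lambda)$. The constants $f_u,f_{\lambda v}$ and the region $|y|>r_0$ together contribute no less than $-CT_{r_0}(v)$. By Lemma \ref{L:geo}(i), $T_{r_i}(v)\le C\varrho^{j-i}$. Hence
$$
S\ge cg-C\Sigma_j^+(\lambda)\ge cg/2=:k
$$
if $C_1$ is large. We may assume $k\le1$, since $g\le Q$.

Let $h:=(u-\lambda v)_+$ and take $a=1/4$, $b=1/2$ in Lemma \ref{L:energy}. Here $\gamma=1$ and $\bar p=2$. We have $\tau\le C\int_{B_1}h\le CA_j^+(\lambda)$, which is at most $c_0k$ if $C_1$ is large. So
$$
k\int_{B_{1/4}}h\le C\int_{B_1}h^2=2C\int_0^\infty\!\!\int_{B_1}\big(u-(\lambda+t)v\big)_+v\,dx\,dt\le C\int_0^\infty A_j^+(\lambda+t)\,dt .
$$
This is \eqref{e:star}. The last assertion is Lemma \ref{L:point}.

For the sign $-$, we may assume $\lambda>Q^{-1}$, and the same argument applies to the pair $(\lambda v,u)$ with $t=u(x)$. \qed

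\smallskip

The important feature of \eqref{e:star} is its homogeneity. If $A_j^+$ decays like a power of large degree $m$ above $\mu_j$, then \eqref{e:star} gains a factor of order $1/m$, however small the oscillation already is. The next proposition uses only Lemma \ref{L:level}.

\begin{prp}\label{P:env}
There are constants $m\ge P$ and $\eps_0>0$, and real numbers $e_j$, such that with $\eps_j:=\eps_0(1-1/m)^j$,
\begin{equation}\label{e:env}
A_j^\pm(e_j\pm t)\le\frac{\eps_j}m\Big(\frac{\eps_j}t\Big)^m\quad\hbox{for all }t\ge\eps_j\hbox{ and }j\ge0 .
\end{equation}
Moreover, $|\mu_j-e_j|\le3\eps_j/2$, and $C_1\Sigma_j^\pm(e_j\pm t)\le\eps_j/2$ for $t\ge\eps_j$.
\end{prp}

\pf Put $\ell:=16C_1$, $\eps_0:=Q\vee4C_1$ and $e_0:=0$. Below, $m$ is taken large depending only on $(C_1,\varrho,P)$. We construct $e_j$ inductively with $|e_{j+1}-e_j|=\ell\eps_j/m$. The bound \eqref{e:env} holds for $j=0$ by Lemma \ref{L:level}(i). Assume it holds up to $j$.

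\emph{Step 1: the median and the tail.} Lemma \ref{L:level}(ii) with $\lambda=e_j\pm\eps_j$ gives
$$
|\mu_j-e_j|\le(1+C_1/m)\eps_j\le3\eps_j/2 .
$$
Next let $t\ge(1-(\ell+1)/m)\eps_j$ and $i\le j$. Since $|e_i-e_j|\le\ell(\eps_i-\eps_j)$, Lemma \ref{L:level}(i) and \eqref{e:env} at index $i$ give
$$
A_i^\pm(e_j\pm t)\le\frac{\eps_i}m+C_1(\ell+1)\Big(\eps_i-\eps_j+\frac{\eps_j}m\Big).
$$
We have $\sum_{l\ge0}\varrho^l\big((1-1/m)^{-l}-1\big)\to0$ as $m\to\infty$. Also $C_1\varrho^j\le\eps_j/4$ once $1-1/m\ge\varrho$. So for large $m$,
\begin{equation}\label{e:tail}
C_1\Sigma_j^\pm(e_j\pm t)\le\eps_j/2\quad\hbox{for }t\ge\big(1-(\ell+1)/m\big)\eps_j .
\end{equation}
Hence \eqref{e:star} is available at these levels whenever $g\ge\eps_j/2$.

\emph{Step 2: moving the center.} The two signs play symmetric roles, so we may assume $\mu_j\ge e_j$. We set $e_{j+1}:=e_j+\ell\eps_j/m$.

Measure levels from $e_j$, and measure both levels and the values of $A^\pm$ in units of $\eps_j$. This does not change \eqref{e:star}. Now $e_j=0$, $\eps_j=1$ and $0\le\mu_j\le3/2$. Since $(1-1/m)^{m+1}\ge1/8$, it suffices to prove
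\begin{equation}\label{e:goal}
A_{j+1}^\pm(\ell/m\pm t)\le\frac{t^{-m}}{8m}\quad\hbox{for }t\ge1-1/m .
\end{equation}

\emph{Sign $+$ and $t\le2$.} Here $t+\ell/m\ge1$. By Lemma \ref{L:level}(i) and Bernoulli's inequality,
$$
A_{j+1}^+(t+\ell/m)\le\frac{C_1}m(t+\ell/m)^{-m}\le\frac{C_1}{1+\ell/2}\,\frac{t^{-m}}m\le\frac{t^{-m}}{8m}.
$$

\emph{Sign $+$ and $t>2$.} Here $g\ge t-3/2\ge t/4\ge1/2$. By \eqref{e:star} and \eqref{e:env},
$$
A_{j+1}^+(t+\ell/m)\le\frac{4C_1}t\cdot\frac{t^{1-m}}{m(m-1)},
$$
which gives \eqref{e:goal} for large $m$.

\emph{Sign $-$.} The level is $-t'$, where $t':=t-\ell/m\ge1-(\ell+1)/m\ge1/2$. Since $\mu_j\ge0$, we have $g\ge t'$. We claim that, for some $C_2$ depending only on $C_1$,
$$
\int_{t'}^\infty A_j^-(-\xi)\,d\xi\le C_2m^{-2}(t')^{1-m}.
$$
For $t'\ge1$ this follows from \eqref{e:env}. For $t'<1$, the additional integral over $[t',1]$ is at most $(1-t')\big(1/m+C_1(1-t')\big)$ by the Lipschitz bound, and $1-t'\le(\ell+1)/m$. This proves the claim.

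Since $(t/t')^m\le(1+2\ell/m)^m\le e^{2\ell}$, inequality \eqref{e:star} yields
$$
A_{j+1}^-(-t')\le C_1C_2m^{-2}(t')^{-m}\le\frac{C_1C_2e^{2\ell}}m\cdot\frac{t^{-m}}m .
$$
This gives \eqref{e:goal} for large $m$, and completes the induction. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{T2}.}
Let $j$ be so large that $\eps_j\le1/9$, and take $\lambda:=e_j\pm\sqrt{\eps_j}$. By Proposition \ref{P:env},
$$
g:=\pm(\lambda-\mu_j)\ge\sqrt{\eps_j}/2\ge C_1\Sigma_j^\pm(\lambda),\qquad A_j^\pm(\lambda)\le\eps_j^{1+m/2}.
$$
As $m\ge P$, we have $\eps_j^{1+m/2}\le g^P/C_1$ for all $j$ larger than a constant. Lemma \ref{L:level}(iii) then gives $A_{j+1}^\pm(\lambda)=0$, that is,
$$
|u/v-e_j|\le\sqrt{\eps_j}\quad\hbox{on }D\cap B_{r_{j+1}} .
$$
Both $\eps_j$ and $r_j$ decay geometrically. Together with \eqref{e:Q}, this gives $\beta>0$ such that
\begin{equation}\label{e:bdry}
\mathop{\rm osc}_{D\cap B(z,\rho)}\log\frac uv\le C\rho^\beta\quad\hbox{for }z\in\partial D\cap B(z_0,3/2)\hbox{ and }\rho\le r_0 .
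\end{equation}

Now let $x,y\in D\cap B(z_0,1)$. By \eqref{e:Q}, we may assume that $|x-y|$ is smaller than a fixed small constant. Put $\delta:={\rm dist}(x,D^c)\wedge1$.

Suppose first that $|x-y|\le\delta^2/(4C_0)$. We apply \eqref{e:Ho}, Lemma \ref{L:sup} and \eqref{e:Har} with $\rho=\delta/C_0$, and obtain
$$
|\log u(x)-\log u(y)|\le C(|x-y|/\delta)^{\alpha_0}\le C|x-y|^{\alpha_0/2}.
$$
The same holds for $v$.

Otherwise $\delta\le C|x-y|^{1/2}$. Then $x$ and $y$ lie in a ball $B(z,C|x-y|^{1/2})$ with $z\in\partial D\cap B(z_0,3/2)$, and \eqref{e:bdry} applies. The theorem follows with $\alpha=(\alpha_0\wedge\beta)/2$. \qed

\section{Appendix}

For completeness, we derive Lemma \ref{L:sup} from \eqref{e:LB}.

\medskip

\noindent{\bf Proof of Lemma \ref{L:sup}.}
By scaling, we may assume $u\in\sH(D,B_1)$ and $r=1/C_0$, with $C_0$ to be chosen.

We first check that $\sL u\le f_u$ in all of $B_1$. Let $0\le\varphi\in C_c^\infty(B_1)$ and $\psi:=(u/\epsilon)\wedge1$. Then $\varphi\psi$ is a valid test function, so $\sE(u,\varphi\psi)\le f_u\int\varphi$. If $u(x)>u(y)$, then $[\varphi\psi]\ge\psi(x)[\varphi]$, and $\psi(x)\to1$ as $\epsilon\to0$. Dominated convergence gives $\sE(u,\varphi)\le f_u\int\varphi$.

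Put $T:=f_u+\int u(y)^{p-1}(1+|y|)^{-d-sp}dy$ and $U(a):=\sup_{B_a}u$. By \eqref{e:LB}, $U(a)$ is finite for $a<1$. Let $1/2\le a<b\le3/4$, $x\in B_a$ and $\rho:=(b-a)/4$. Then
$$
\rho^{sp}T_\rho(u;x)\le C\rho^{-d}T,\qquad\int_{B(x,2\rho)}u^p\le CU(b)T .
$$
So \eqref{e:LB} and Young's inequality give
$$
U(a)\le\tfrac12U(b)+C\big((b-a)^{-d}T\big)^{1/(p-1)} .
$$
The standard iteration lemma \cite[Lemma 6.1]{Gi} yields $U(1/2)^{p-1}\le C'T$.

Choose $C_0\ge4$ so that $C'|B_r|\le1/2$ for $r=1/C_0$. Then $\int_{B_r}u^{p-1}\le T/2$, and hence $T\le2T_r(u)$. Since $B_{2r}\subset B_{1/2}$, the first inequality of the lemma follows. The second follows by integrating the first over $B_r\setminus B_{r/2}$. \qed

\end{document}
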